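# Nori's theorems for arbitrary varieties, with degree bounds depending only on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y\subset\mathbb P^N$ be any quasi-projective complex scheme, and let $X$ be its intersection with $h$ very general hypersurfaces of degrees at least $a\ge2$. Let $Z$ be a homologically nontrivial cycle on $Y$ of codimension $c$ and dimension $d+h$, with $d>0$. We prove that if $h(a-1)\ge 2c$, then $Z\cdot X$ is not algebraically trivial. It is not even homologous to zero on a closed subset of $X$ of dimension $2d$. This removes every hypothesis on singularities from a theorem of Di Gennaro, Franco and Marini, and replaces its unspecified degree bound by an explicit one independent of $Y$. The main step is a version of Nori's connectivity theorem for all $Y$, again with a bound independent of $Y$. For hypersurface sections this bound is $2\dim X+1$, which is optimal.

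## 1. Introduction

Schemes are separated and of finite type over $\mathbb C$ unless stated otherwise. Homology, cohomology and Chow groups have rational coefficients.

Fix $P=\mathbb P^N$ with $N\geq1$, integers $n\ge0$ and $h\ge1$, and degrees $a_1,\dots,a_h\ge2$. Put
$$a=\min_\alpha a_\alpha,\qquad V_\alpha=H^0(P,\mathcal O(a_\alpha)),\qquad V=V_1\oplus\dots\oplus V_h .$$
Let $Y$ be a scheme of dimension at most $n+h$, with a quasi-finite morphism $\phi:Y\to P$. For example, $Y$ may be a locally closed subscheme of $P$.

For $f\in V$, let $X_f\subset Y$ be the zero scheme of $\phi^*f$. For a morphism $T\to V$, let $X_T\subset Y\times T$ be the corresponding family. A class $Z\in CH_{d+h}(Y)$ has a Gysin restriction $Z\cdot X_f\in CH_d(X_f)$ [Fu]. "Very general" means outside a countable union of proper closed subsets.

### Previous results

**Smooth varieties.** Let $Y$ be smooth and projective of dimension $n+h$, and let $a$ be sufficiently large in terms of $Y$. Nori [No] proved that
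$$H^k(Y\times T,X_T)=0\quad\text{for all }k\le 2n\text{ and all smooth }T\to V. \tag{1}$$
He deduced that if $f$ is very general, $0\le r<d$ and $cl(Z)\ne0$, then $Z\cdot X_f\notin A_rCH_d(X_f)$. Here $A_\bullet$ is Nori's filtration, recalled in §5, and $A_0$ is algebraic equivalence. Friedlander [Fr2] studied these cycles in relation to the topological filtration.

**Effective bounds.** Paranjape [Pa] proved (1) for
$$a\ge 2n+1+m_Y,\qquad m_Y=\max_p\big(\operatorname{reg}\Omega_Y^p-p-1\big).$$
Nagel [Na] gave refined bounds, and Otwinowska [Ot] obtained asymptotic results for non-dominant families. All these bounds depend on $Y$. The number $m_Y$ is unbounded in each dimension: for a smooth hypersurface of degree $e$ it is at least $e-2$.

Voisin [Vo] showed that the bound $2n+1$ is optimal for hypersurfaces in $\mathbb P^{n+1}$, $n\geq 2$. There are logarithmic variants of (1) [AS, Ag] and a $\mathcal D$-module reformulation [Br]. For the Noether–Lefschetz theorem on class groups of normal threefolds, bounds independent of the variety are known [RS, Ji].

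**Singular varieties.** Di Gennaro, Franco and Marini treated isolated singularities in [DFM1], where they note that no connectivity theorem was known for singular varieties. In [DFM2, Theorem 1] they prove that $Z\cdot X_f$ is not algebraically trivial when $Y$ is projective, $d>0$, $cl(Z)\neq0$, $f$ is very general, $a$ exceeds an unspecified constant depending on $Y$, and
$$\dim Y_{\rm sing}\le\min\{d+h-1,\ n-1\}. \tag{2}$$

### New results

We use the niveau filtration on cycles (compare [BO, Fr1]). Let $\operatorname{Niv}_rCH_d(X)$ consist of the classes represented by a cycle that lies on a closed subset $S\subset X$ with $\dim S\le d+r+1$ and has class zero in $H^{BM}_{2d}(S)$. It contains $A_rCH_d(X)$, and hence all algebraically trivial classes (Lemma 5.1).

**Theorem A.** *Let $0\le r<d\le n$ and suppose that*
$$(d-r+h-1)\,a\ \ge\ 2(n-d)+h. \tag{3}$$
*Then for very general $f\in V$, and for every $Z\in CH_{d+h}(Y)$ whose class in $H^{BM}_{2(d+h)}(Y)$ is nonzero,*
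$$Z\cdot X_f\notin \operatorname{Niv}_rCH_d(X_f).$$
*In particular, no nonzero multiple of $Z\cdot X_f$ is algebraically equivalent to zero.*

Condition (3) holds for all $r<d$ once $h(a-1)\ge2(n-d)$. So $a\ge 2(n-d)+1$ always suffices, and quadrics suffice when $h\ge2(n-d)$.

If $Y\subset P$ is closed and $a_\alpha$ is large, then $V_\alpha$ surjects onto $H^0(Y,\mathcal O_Y(a_\alpha))$. Thus Theorem A contains [DFM2, Theorem 1]. It drops (2) and allows $Y$ to be non-normal, reducible or non-complete. It also gives a stronger conclusion under an explicit bound.

The connectivity theorem behind it allows coefficients. Say that a local system on a smooth variety $T$ has **level $\le\lambda$** if it is an iterated extension of subquotients of local systems $R^iw_*\mathbb Q$, with $w:W\to T$ smooth and projective and $i\le\lambda$. The constant sheaf has level $\le0$.

**Theorem B.** *Let $T\to V$ be a smooth morphism, with $T$ connected and quasi-projective of dimension $\mu$. Let $\mathbb L$ be a local system on $T$ of level $\le\lambda$. Let $k$ be an integer such that*
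$$k+\lambda\le 2n\qquad\text{and}\qquad \Big(n+h-\Big\lceil\frac{k+\lambda}2\Big\rceil\Big)\,a\ \ge\ k+h. \tag{4}$$
*Then the Gysin map*
$$H^{BM}_{2(n+h+\mu)-i}(Y\times T,\mathbb L)\longrightarrow H^{BM}_{2(n+\mu)-i}(X_T,\mathbb L)$$
*is bijective for $i<k$ and injective for $i=k$.*

If $Y$ is smooth of pure dimension $n+h$, this is the restriction map on $H^i$. Taking $\lambda=0$ and $k=2n$, we find that **(1) holds for every smooth $Y$ as soon as $h(a-1)\ge 2n$**. To my knowledge, a bound independent of $Y$ is new even for smooth projective varieties. For $h=1$ the bound is $a\ge2n+1$, which cannot be lowered, by [Vo].

We also obtain a Noether–Lefschetz theorem with no condition on singularities.

**Corollary C.** *Let $1\le d\le n$ and $(d+h-1)a\ge2(n-d)+h+1$. For very general $f$, the class of every $d$-cycle on $X_f$ lies in the image of the Gysin map $H^{BM}_{2(d+h)}(Y)\to H^{BM}_{2d}(X_f)$.*

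For curves on surfaces in a threefold this is the classical bound $a\ge4$.

### Method

Three ideas come from Nori: comparing the Hodge filtration on a compactification with the naive filtration on an open variety, using Hodge symmetry, and spreading out cycles. The use of regularity of kernel bundles follows Green and Paranjape (see [Pa]).

The new step is to push the universal family forward to $P$, before $Y$ is chosen. This gives mixed Hodge modules on $P$. Saito's vanishing theorem shows that each simple constituent produces a global section after a twist that depends only on the dimension of its support. A computation on projective space then restricts which constituents can occur (Proposition 3.1). The scheme $Y$ enters only afterwards, through the left $t$-exactness of $\phi^!$, so its differential forms play no role.

## 2. Preliminaries

### Mixed Hodge modules

We use algebraic mixed Hodge modules on smooth varieties [Sa], with left $\mathcal D$-modules. The Hodge filtration is written decreasingly, $F^p=F_{-p}$, and is the usual one for a variation of Hodge structure. Coherent cohomology is taken in the Zariski topology. We need the following standard facts.

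**(H1)** Mixed Hodge modules form an abelian category in which objects have finite length. Each $F^p$ is an exact functor to coherent sheaves, and $F^p\mathcal M=0$ for $p\gg0$. A complex has weights $\ge w$ if its $i$-th cohomology has weights $\ge w+i$ for all $i$. The direct image $\pi_*$ by any morphism preserves this property [Sa, §4.5].

**(H2)** A simple object $\mathcal Q$ of weight $w$, with support of dimension $s$ and codimension $c$, is the intersection complex of a variation of Hodge structure $\mathcal V$ of weight $w-s$. If $F^{p+c}\mathcal V\ne0$, then $F^p\mathcal Q\ne0$, by the formula for the filtered direct image under a closed embedding.

**(H3)** Let $\bar\pi:P\times\bar T\to P$ be the projection, with $\bar T$ smooth and projective of dimension $\mu$. For a mixed Hodge module $\mathcal M$ on $P\times\bar T$, let $C=\Omega^\bullet_{P\times\bar T/P}\otimes\mathcal M$, in degrees $0,\dots,\mu$, with $F^pC^i=\Omega^i\otimes F^{p-i}\mathcal M$. Then $R^k\bar\pi_*C$ underlies $\mathcal H^{k-\mu}\bar\pi_*\mathcal M$. The map $R^k\bar\pi_*F^pC\to R^k\bar\pi_*C$ is injective, with image $F^p$ [Sa, 2.14].

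**(H4)** For a mixed Hodge module $\mathcal M$ on $P$, we have $\mathbb H^i(P,\operatorname{gr}_F^p\operatorname{DR}(\mathcal M)\otimes\mathcal O(\ell))=0$ for $i>0$ and $\ell\ge1$. Here $\operatorname{DR}(\mathcal M)$ is placed in degrees $-N,\dots,0$ [Sa, 2.33].

**(H5)** Let $j:U\to S$ be the complement of a simple normal crossing divisor $D$ in a smooth variety. Let $\mathbb L$ be a variation of Hodge structure of geometric origin on all of $S$, with filtered bundle $\mathcal L$. Then $j_!(\mathbb L|_U)[\dim S]$ has underlying module $\mathcal N_0\otimes\mathcal L$, with the tensor product filtration. Here
$$\mathcal N_0=\mathcal D_S/\mathcal D_S\cdot T_S(-\log D),$$
and $F^{-i}\mathcal N_0$ is the image of the operators of order $\le i$ [Sa, §3, especially 3.10–3.11].

### Two vanishing lemmas

The first lemma is a known consequence of (H4); compare [MP] for Hodge ideals.

**Lemma 2.1.** *Let $\mathcal M$ be a mixed Hodge module on $P$.*

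1. *$H^i(P,F^p\mathcal M\otimes\omega_P(\ell))=0$ for all $p$, all $i>0$ and all $\ell\ge1$.*
2. *If $\mathcal M$ has a subquotient $\mathcal Q$ with support of dimension $s$ and $F^p\mathcal Q\ne0$, then $H^0(P,F^p\mathcal M\otimes\omega_P(s+1))\ne0$.*

*Proof.* (1) Put $G^p=\omega_P\otimes\operatorname{gr}_F^p\mathcal M$. We show by descending induction on $p$ that $G^p(\ell)$ has no higher cohomology for all $\ell\ge1$.

The Euler sequence gives a finite left resolution of $\bigwedge^iT_P$ by sums of line bundles $\mathcal O(b)$ with $b\ge0$. It stays exact after tensoring with any sheaf. By induction, $G^{p+i}\otimes\bigwedge^iT_P(\ell)$ therefore has no higher cohomology for $i\ge1$. So in positive degrees the hypercohomology of
$$\big[\,G^{p+N}\otimes\textstyle\bigwedge^NT_P\to\dots\to G^{p+1}\otimes T_P\to G^p\,\big]\otimes\mathcal O(\ell)$$
equals the cohomology of $G^p(\ell)$. It vanishes by (H4).

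(2) Put $\mathcal F=F^p\mathcal Q\otimes\omega_P(s+1)$. Then $H^i(\mathcal F(-i))$ vanishes for $1\le i\le s$ by (1), and for $i>s$ by dimension. So $\mathcal F$ is $0$-regular, hence globally generated, and $H^0(\mathcal F)\ne0$. By (H1) and (1), the functor $H^0(P,F^p(-)\otimes\omega_P(s+1))$ is exact. It is therefore nonzero on $\mathcal M$. ∎

Define vector bundles $M_\alpha$ on $P$ by
$$0\to M_\alpha\to V_\alpha\otimes\mathcal O_P\to\mathcal O_P(a_\alpha)\to0 .$$

**Lemma 2.2.** *Let $G$ be a tensor product of $j\ge0$ bundles taken from the $M_\alpha$, with repetitions allowed. Then $H^v(P,G(b))=0$ whenever*
$$v\ge1,\qquad b\ge-N,\qquad b+(v-1)a\ge j-v .$$

*Proof.* We use induction on $j$, the case $j=0$ being clear. The defining sequence shows that $M_\alpha$ is $1$-regular. Hence $G$ is $j$-regular [La, 1.8.9], which settles the case $v=1$.

For $v\ge2$, write $G=M_\alpha\otimes G'$. In the exact sequence
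$$H^{v-1}(G'(b+a_\alpha))\to H^v(G(b))\to V_\alpha\otimes H^v(G'(b)),$$
both outer terms vanish by induction. ∎

## 3. The estimate on projective space

Let $T\to V$ be as in Theorem B, and let $\pi:P\times T\to P$ be the projection. Let $\mathcal X_\alpha\subset P\times T$ be the zero scheme of the tautological section $f_\alpha$ of $\pi^*\mathcal O(a_\alpha)$. When $T=V$, these are transversal hyperplane subbundles of $P\times V\to P$. Since $T\to V$ is smooth, they always form a simple normal crossing divisor relative to $P$.

For a nonempty subset $J\subset\{1,\dots,h\}$, put $g=|J|$ and $D=\sum_{\alpha\in J}\mathcal X_\alpha$. Let $j_J:U_J\to P\times T$ be the complement of $D$.

In this section $\mathbb L=R^\lambda w_*\mathbb Q$, for a smooth projective $w:W\to T$. Its filtered bundle $\mathcal L$ satisfies $F^{\lambda+1}\mathcal L=0$. We use the same letters for pullbacks. Set
$$K_J=R\pi_*\,j_{J!}\mathbb L\,[2N],$$
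regarded as a complex of mixed Hodge modules on $P$.

**Proposition 3.1.** *Suppose that ${}^p\mathcal H^\kappa(K_J)$ has a simple subquotient $\mathcal Q$ with support of dimension $s$. If $u\ge1$ is an integer with*
$$2u-1\le s-\kappa-g-\lambda,$$
*then*
$$(u+g-1)\,a\le\kappa+s .$$

*Proof.* Put $p=u+\kappa+\lambda$ and $A=\omega_P(s+1)$. Write $\mathcal M={}^p\mathcal H^\kappa(K_J)$ and $\mathcal N=j_{J!}\mathbb L[N+\mu]$. Then $\mathcal M=\mathcal H^{\kappa+N-\mu}\pi_*\mathcal N$.

**Step 1: $H^0(P,F^p\mathcal M\otimes A)\ne0$.**

For $I\subset J$, put $\mathcal X_I=\bigcap_{\alpha\in I}\mathcal X_\alpha$, with $\mathcal X_\emptyset=P\times T$. The resolution
$$0\to j_{J!}\mathbb L\to\mathbb L\to\bigoplus_{|I|=1}\mathbb L|_{\mathcal X_I}\to\bigoplus_{|I|=2}\mathbb L|_{\mathcal X_I}\to\cdots$$
shows that $\mathcal N$ is an iterated extension of the pure modules $\mathbb L|_{\mathcal X_I}[N+\mu-|I|]$. So $\mathcal N$ has weights $\ge\lambda+N+\mu-g$. By (H1), $\mathcal M$ has weights $\ge2N+\kappa+\lambda-g$.

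The variation $\mathcal V$ defining $\mathcal Q$ therefore has weight at least
$$2N+\kappa+\lambda-g-s\ \ge\ 2(p+N-s)-1 .$$
Hodge symmetry gives $F^{p+N-s}\mathcal V\ne0$, so $F^p\mathcal Q\ne0$ by (H2). Now apply Lemma 2.1(2).

**Step 2: passing to $P\times T$.**

Let $C=\Omega^\bullet_\pi\otimes\mathcal N$ be the de Rham complex relative to $\pi$, in degrees $0,\dots,\mu$ and filtered as in (H3). Its differentials are $\mathcal O_P$-linear, so it can be tensored with $A$. We claim that
$$\mathbb H^{\kappa+N}(P\times T,\,F^pC\otimes A)\ne0. \tag{5}$$

Choose a smooth projective compactification $\bar T$ of $T$ whose boundary is a divisor. The inclusion $\jmath:P\times T\to P\times\bar T$ is affine. Hence the $\mathcal D$-module $\jmath_*\mathcal N$ underlies a mixed Hodge module extending $\mathcal N$. Let $\bar C$ be its filtered relative de Rham complex. Since $\bar C=R\jmath_*C$, the natural map $R\bar\pi_*F^p\bar C\to R\bar\pi_*\bar C$ factors as
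$$R\bar\pi_*F^p\bar C\longrightarrow R\pi_*F^pC\longrightarrow R\pi_*C=R\bar\pi_*\bar C. \tag{6}$$

By (H3), each cohomology sheaf of $R\bar\pi_*F^p\bar C$ is $F^p$ of a mixed Hodge module. By Lemma 2.1(1), the edge map
$$\mathbb H^{\kappa+N}(P,R\bar\pi_*F^p\bar C\otimes A)\to H^0(P,F^p\mathcal M\otimes A)$$
is an isomorphism. Its composite with the inclusion into $H^0(P,\mathcal M\otimes A)$ is nonzero, by Step 1. By (6) and the naturality of edge maps, this composite factors through the group in (5). This proves (5).

**Step 3: a logarithmic model.**

Write $\mathcal N=\mathcal N_0\otimes\mathcal L$ as in (H5), and let $\mathbf e\in\mathcal N_0$ be the class of $1$. The sections of $\Omega^i_\pi(\log D)(-D)$ are regular forms. We claim that $\eta\otimes l\mapsto\eta\otimes\mathbf e\otimes l$ defines a quasi-isomorphism
$$\Omega^\bullet_\pi(\log D)(-D)\otimes F^{p-\bullet}\mathcal L\longrightarrow F^pC. \tag{7}$$

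Choose étale coordinates consisting of coordinates on $P$ and functions $x_1,\dots,x_\mu$, such that $D=\{x_1\cdots x_b=0\}$. For $i>b$ we have $\partial_i\mathbf e=0$. For $i\le b$ we have $x_i\partial_i\mathbf e=0$, and $dx_i\wedge\eta$ is divisible by $x_i$. So (7) is a map of complexes.

Suppose first that $\mathcal L=\mathcal O$. Then $\operatorname{gr}_FC$ is the Koszul complex of $\xi_1,\dots,\xi_\mu$ acting on
$$\mathcal O[\xi_1,\dots,\xi_\mu]/(x_1\xi_1,\dots,x_b\xi_b,\ \xi_{b+1},\dots,\xi_\mu).$$
In one variable, multiplication by $\xi$ on $\mathbb C[x,\xi]/(x\xi)$ has kernel $x\mathbb C[x]$ and cokernel $\mathbb C[x]$. These are the two terms of $\Omega^\bullet(\log D)(-D)$. The Künneth formula and flat pullback show that our map is a quasi-isomorphism on every $\operatorname{gr}_F^q$.

For general $\mathcal L$, filter the two graded complexes further by the Hodge degree in $\mathcal L$. This reduces us to the previous case, tensored with the bundles $\operatorname{gr}_F\mathcal L$. Since $F^q=0$ on both sides for $q\gg0$, the claim follows.

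**Step 4: the computation.**

By (5) and (7), there is an $i\ge p-\lambda=u+\kappa$ such that
$$H^{\kappa+N-i}\big(P\times T,\ \Omega^i_\pi(\log D)(-D)\otimes F^{p-i}\mathcal L\otimes A\big)\ne0 .$$
Apply the Leray spectral sequence over $T$, and cohomology and base change. For some $t\in T$ and some $q\le\kappa+N-i$, the restriction of this bundle to $P\times\{t\}$ has nonzero $H^q$.

Put $\mathcal T=T_\pi(-\log D)$ and $a_J=\sum_{\alpha\in J}a_\alpha$. On $P\times\{t\}$ the bundle $F^{p-i}\mathcal L$ is trivial, and $\mathcal O(D)$ restricts to $\mathcal O(a_J)$. Serre duality gives
$$H^v\big(P,\ \textstyle\bigwedge^i\mathcal T_t\otimes\mathcal O(a_J-s-1)\big)\ne0,\qquad v=N-q\ \ge\ i-\kappa\ \ge\ u. \tag{8}$$

The bundle $\mathcal T$ is the kernel of the surjection of vector bundles
$$T_\pi\oplus\mathcal O^J\to\bigoplus_{\alpha\in J}\pi^*\mathcal O(a_\alpha),\qquad(\vartheta,(c_\alpha))\mapsto(\vartheta f_\alpha-c_\alpha f_\alpha)_\alpha .$$
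On $P\times\{t\}$, this is a linear map $T_tT\oplus\mathbb C^J\to\bigoplus_{J}V_\alpha$ followed by evaluation. The linear map is surjective because $T\to V$ is smooth. So $\mathcal T_t$ is the direct sum of $\bigoplus_JM_\alpha$ and a trivial bundle. Hence $\bigwedge^i\mathcal T_t$ is a direct summand of a sum of bundles $G$ as in Lemma 2.2, with $j\le i$.

We have $v\ge1$ and $a_J-s-1\ge-N$. So (8) and Lemma 2.2 force
$$a_J-s-1+(v-1)a\ <\ i-v\ \le\ \kappa .$$
Since $a_J\ge ga$ and $v\ge u$, we get $(u+g-1)a\le\kappa+s$. ∎

## 4. Proof of Theorem B

Put
$$m=n+h,\qquad e=m-\lceil(k+\lambda)/2\rceil .$$
Then (4) gives
$$e\ge h,\qquad 2e\le2m-k-\lambda,\qquad ea\ge k+h. \tag{9}$$

**The Gysin map.** Let $\iota:\mathcal X=\bigcap_\alpha\mathcal X_\alpha\to P\times T$ be the inclusion. It is smooth of codimension $h$. Let $j$ be the inclusion of its complement, and put $\Phi=\phi\times\mathrm{id}_T$, so that $X_T=\Phi^{-1}(\mathcal X)$.

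The Thom class of $\mathcal X$ is a morphism $\theta:\iota_*\mathbb Q_{\mathcal X}\to\mathbb Q_{P\times T}[2h]$. The Gysin map is cap product with $\Phi^*\theta$. Up to shift, it is induced by
$$R\mathcal Hom(\Phi^*\theta,\Phi^!\mathbb L)=\Phi^!R\mathcal Hom(\theta,\mathbb L).$$
By the Thom isomorphism, $R\mathcal Hom(\theta,\mathbb L)[2h]$ is the restriction map $\mathbb L\to\iota_*\iota^*\mathbb L$. Thus the map in Theorem B is
$$H^{i-2m}(Y\times T,\Phi^!\mathbb L[2N])\longrightarrow H^{i-2m}(Y\times T,\Phi^!\iota_*\iota^*\mathbb L[2N]).$$

Use the triangle $j_!\mathbb L\to\mathbb L\to\iota_*\iota^*\mathbb L$ and the base change isomorphism $R\mathrm{pr}_{Y*}\Phi^!=\phi^!R\pi_*$. The theorem becomes the statement that
$$H^{i-2m}(Y,\phi^!R\pi_*j_!\mathbb L[2N])=0\quad\text{for }i\le k. \tag{10}$$

**Reductions.** Condition (4) persists when $k$ or $\lambda$ decreases, so we may take $i=k$. The vanishing (10) is stable under extensions and direct summands of $\mathbb L$. By Deligne's semisimplicity theorem, subquotients of $R^iw_*\mathbb Q$ are direct summands. So we may take $\mathbb L=R^\lambda w_*\mathbb Q$.

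The complement of $\mathcal X$ is the union of the sets $U_{\{\alpha\}}$. Hence there is a Mayer–Vietoris resolution
$$\cdots\to\bigoplus_{|J|=2}j_{J!}\mathbb L\to\bigoplus_{|J|=1}j_{J!}\mathbb L\to j_!\mathbb L\to0 .$$
It suffices to prove that $H^{k+g-1-2m}(Y,\phi^!K_J)=0$ for every nonempty $J$, where $g=|J|$.

Suppose this fails for some $J$. Then some ${}^p\mathcal H^\kappa(K_J)$ has a simple subquotient $\mathcal Q$ with
$$H^{k+g-1-2m-\kappa}(Y,\phi^!\mathcal Q)\ne0. \tag{11}$$
Let $s$ be the dimension of its support. We use two facts from [BBD, §§2.2 and 4.2]:

- the functor $\phi^!$ is left exact for the perverse $t$-structure, because $\phi$ is quasi-finite;
- an object of ${}^pD^{\ge c}$ with support of dimension $\le\sigma$ has no cohomology sheaves, and so no hypercohomology, in degrees below $c-\sigma$.

**Case 1: $s\le m$.** The complex $\phi^!\mathcal Q$ lies in ${}^pD^{\ge0}$ and has support of dimension $\le s$. So (11) gives $\kappa\le k+g-1-2m+s$. By (9),
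$$s-\kappa-g-\lambda\ \ge\ 2m-k-\lambda-2g+1\ \ge\ 2(e-g)+1 .$$
Proposition 3.1 applies with $u=e-g+1\ge1$. It gives
$$ea\le\kappa+s\le k+g-1<k+h,$$
contradicting (9).

**Case 2: $s=m+\epsilon$ with $\epsilon\ge1$.** Let $i_0:Y'\to P$ be the closure of $\phi(Y)$. It has dimension less than $s$, so $\mathcal Q$ has no nonzero perverse subobject supported on $Y'$. Thus $i_0^!\mathcal Q\in{}^pD^{\ge1}$. Since $Y\to Y'$ is quasi-finite, also $\phi^!\mathcal Q\in{}^pD^{\ge1}$.

As $\dim Y\le m$, (11) gives $\kappa\le k+g-2-m$. Hence
$$s-\kappa-g-\lambda\ \ge\ 2(e-g)+2+\epsilon .$$
Proposition 3.1 applies with $u=e-g+1+\lceil\epsilon/2\rceil$. Since $a\ge2$, it gives
$$ea+\epsilon\ \le\ (e+\lceil\epsilon/2\rceil)\,a\ \le\ \kappa+s\ \le\ k+g-2+\epsilon .$$
This again contradicts (9). ∎

## 5. Algebraic cycles

### Comparison of filtrations

Nori's subgroup $A_rCH_d(X)$ is generated by the classes $\mathrm{pr}_{X*}(\beta\cdot\Gamma)$. Here $W$ is a smooth projective variety, $\beta\in CH_r(W)$ is homologically trivial, and $\Gamma\in CH_{\dim W+d-r}(W\times X)$. The product is defined for any $X$, because $W$ is smooth. Taking $W$ to be a curve shows that $A_0$ contains all algebraically trivial classes.

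The next lemma is a version for arbitrary schemes of a known comparison (see [Fr1]).

**Lemma 5.1.** *For every scheme $X$, we have $A_rCH_d(X)\subset\operatorname{Niv}_rCH_d(X)$.*

*Proof.* We may assume that $\Gamma$ is a subvariety. Stratify $W$ so that the fibres of $\Gamma\to W$ have constant dimension over each stratum. By the moving lemma, choose a representative of $\beta$ meeting all strata properly.

If $\dim W\le2r+1$, put $W'=W$. Otherwise let $W'$ be the intersection of $c=\dim W-2r-1$ general hypersurface sections of high degree containing the support of $\beta$. Then $W'$ meets each stratum in codimension at least $c$. Moreover $W\setminus W'$ is smooth and is a union of $c$ affine open sets. Therefore $H_{2r+1}(W,W')=0$.

In both cases $\beta$ is homologous to zero on $W'$, and $\Gamma'=\Gamma\cap(W'\times X)$ has dimension $\le d+r+1$. Refined Gysin maps are compatible with cycle classes [Fu, Theorem 19.2]. So the refined product $\beta\cdot\Gamma\in CH_d(\Gamma')$ is homologous to zero on $\Gamma'$. Push it forward to the closed set $\mathrm{pr}_X(\Gamma')$. ∎

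### Levels of direct images

**Lemma 5.2.** *Let $\rho:S\to T$ be a morphism defined over an algebraically closed subfield $k_0\subset\mathbb C$. Suppose that $T$ is smooth and irreducible, and that the generic fibre has dimension $\le\delta$. After replacing $T$ by a dense open subset defined over $k_0$, each $R^\nu\rho_!\mathbb Q$ is a local system of level $\le2\delta-\nu$.*

*Proof.* We use induction on $\delta$, starting with an empty generic fibre. We may take $S$ reduced. Apply resolution of singularities to the generic fibre and shrink $T$. We obtain an open set $S^\circ\subset S$ that is also open in a smooth projective family $w:W\to T$ of pure relative dimension $\delta$, such that $S'=S\setminus S^\circ$ and $W'=W\setminus S^\circ$ have generic fibres of dimension $\le\delta-1$.

Write $R^\nu(-)$ for the direct images with compact support on $T$. By hard Lefschetz, $R^\nu(W)\cong R^{2\delta-\nu}(W)$, so it has level $\le2\delta-\nu$. Now apply the induction hypothesis to $S'$ and $W'$, and use the long exact sequences
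$$\cdots\to R^{\nu-1}(W')\to R^\nu(S^\circ)\to R^\nu(W)\to\cdots,$$
$$\cdots\to R^\nu(S^\circ)\to R^\nu(S)\to R^\nu(S')\to\cdots .$$
The conclusion follows, since a bound on the level is preserved by subquotients and extensions. ∎

### Proof of Theorem A

**Step 1: spreading out.** By Zariski's main theorem, $Y$ is quasi-projective. The Chow varieties of a projective closure have countably many components. So $CH_{d+h}(Y)$ is countable modulo algebraic equivalence.

Choose a countable algebraically closed field $k_0\subset\mathbb C$ over which $Y$, $\phi$ and representatives of all these classes are defined. Let $f\in V$ have coefficients algebraically independent over $k_0$. This is a very general condition, and it does not depend on $Z$.

Suppose that $Z\cdot X_f\in\operatorname{Niv}_rCH_d(X_f)$. We must show that $cl(Z)=0$. Gysin maps preserve algebraic equivalence [Fu, §10.3], so by Lemma 5.1 we may assume that $Z$ is defined over $k_0$.

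By assumption there is a closed set $S_f\subset X_f$ of dimension $\le d+r+1$, and a cycle $z_f$ on $S_f$, such that $z_f$ is homologous to zero on $S_f$ and rationally equivalent on $X_f$ to $Z\cdot X_f$. The set, the cycle and the rational equivalence are defined over a finitely generated extension $K\subset\mathbb C$ of $k_0(f)\cong k_0(V)$.

Let $T$ be an affine $k_0$-variety with function field $K$, smooth over $V$, and put $\mu=\dim T$. After shrinking $T$ over $k_0$, we obtain a closed set $S\subset X_T$ and a $(d+\mu)$-cycle $z$ on $S$ with these properties:

- the components of $z$ are flat over $T$;
- $z=(Z\times T)\cdot X_T$ in $CH_{d+\mu}(X_T)$;
- the conclusion of Lemma 5.2 holds for $S\to T$, with $\delta=d+r+1$.

Extend scalars to $\mathbb C$; the variety $T$ stays connected. The inclusion $K\subset\mathbb C$ defines a point $t\in T$, and the fibres of $S$ and $z$ at $t$ are $S_f$ and $z_f$.

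**Step 2: homology classes as morphisms.** For a morphism $\rho:B\to T$, put $\mathcal A(B)=R\rho_!\mathbb Q_B\in D^b_c(T)$. Verdier duality gives
$$H^{BM}_{\nu+2\mu}(B,\mathbb L)=\operatorname{Hom}(\mathcal A(B),\mathbb L[-\nu]).$$
The class $\Phi^*\theta$ of §4 induces a morphism $\gamma$, which we complete to a triangle
$$\mathcal C\longrightarrow\mathcal A(X_T)\xrightarrow{\ \gamma\ }\mathcal A(Y\times T)[2h]\xrightarrow{+1}.$$
The Gysin map is composition with $\gamma$.

Take $k=2(n-d)$ and $\lambda=2r+1$. Then $k+\lambda<2n$, and the second inequality in (4) is exactly (3). Theorem B gives:

**(a)** $\operatorname{Hom}(\mathcal C,\mathbb L[-\nu])=0$ for all $\nu\ge2d+1$ and all $\mathbb L$ of level $\le2r+1$.

**(b)** A morphism $\mathcal A(Y\times T)[2h]\to\mathbb Q_T[-2d]$ is determined by its composite with $\gamma$.

The classes of $z$ and $Z\times T$ are morphisms
$$\zeta:\mathcal A(S)\to\mathbb Q_T[-2d],\qquad\eta:\mathcal A(Y\times T)[2h]\to\mathbb Q_T[-2d].$$
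Let $\mathrm{res}:\mathcal A(X_T)\to\mathcal A(S)$ be restriction. By Step 1 and [Fu, Theorem 19.2],
$$\zeta\circ\mathrm{res}=\eta\circ\gamma. \tag{12}$$

The class of a flat family of cycles is its trace map, which commutes with base change. So the stalks at $t$ of $\mathcal H^{2d}(\zeta)$ and $\mathcal H^{2d}(\eta)$ are the linear forms
$$cl(z_f):H^{2d}_c(S_f)\to\mathbb Q,\qquad cl(Z):H_c^{2d+2h}(Y)\to\mathbb Q .$$

**Step 3: conclusion.** The map $\mathcal H^{2d}(\zeta)$ is a morphism of local systems on the connected space $T$. It vanishes at $t$, so it is zero. We have
$$\operatorname{Hom}(\tau_{\le2d}\mathcal A(S),\mathbb Q_T[-2d])=\operatorname{Hom}(\mathcal H^{2d}\mathcal A(S),\mathbb Q_T).$$
Hence $\zeta$ factors as
$$\mathcal A(S)\xrightarrow{\ q\ }\mathcal E:=\tau_{>2d}\mathcal A(S)\xrightarrow{\ \zeta'\ }\mathbb Q_T[-2d].$$

The sheaves $\mathcal H^\nu\mathcal E$ are nonzero only for $\nu\ge2d+1$. They are local systems of level at most $2(d+r+1)-\nu\le2r+1$. By (a), $\operatorname{Hom}(\mathcal C,\mathcal E)=0$. So there is a morphism
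$$\psi:\mathcal A(Y\times T)[2h]\to\mathcal E\qquad\text{with}\qquad\psi\circ\gamma=q\circ\mathrm{res}.$$
By (12), $\zeta'\psi\gamma=\eta\gamma$. By (b), $\eta=\zeta'\psi$.

Since $\mathcal H^{2d}\mathcal E=0$, it follows that $\mathcal H^{2d}(\eta)=0$. Taking the stalk at $t$ gives $cl(Z)=0$. ∎

### Proof of Corollary C

Choose $f$ as in Step 1. Spread out a given $d$-cycle $z_f$ on $X_f$ to a flat family $z$ on $X_T$. Apply Theorem B with $\lambda=0$ and $k=2(n-d)+1$; the hypotheses of the corollary are exactly (4). We obtain $cl(z)=\eta\circ\gamma$ for some $\eta\in H^{BM}_{2(d+h+\mu)}(Y\times T)$. Taking stalks at $t$ shows that $cl(z_f)$ is the Gysin image of $\eta_t\in H^{BM}_{2(d+h)}(Y)$. ∎

## 6. Examples and sharpness

**Examples with arbitrary singularities.** Let $Y_0$ be a smooth quadric of dimension $2(d+h)$, with $d\geq1$. Let $\Lambda,\Lambda'$ be maximal linear subspaces from its two rulings. Let $B$ be any projective variety, and let $b\in B$. Put
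$$Y=Y_0\times B,\qquad Z=(\Lambda-\Lambda')\times\{b\},$$
with the Segre embedding. Then $cl(Z)\ne0$, as one sees by projecting to $Y_0$.

For general $f$, the cycle $Z\cdot X_f$ has degree zero. It lies on $X_f\cap(Y_0\times\{b\})$, a smooth complete intersection in projective space of dimension $2d+h>2d$. By the Lefschetz theorem it is homologous to zero there, and hence on $X_f$.

Here $n-d=d+h+\dim B$. By Theorem A, for very general $f$ this cycle has infinite order in the Griffiths group of $X_f$ whenever
$$(d+h-1)\,a\ \ge\ 2d+3h+2\dim B .$$
For instance, cubics suffice when $d\ge2\dim B+3$, whatever the degree and the singularities of $B$. If $B$ is singular, condition (2) always fails. If $B$ is a singular curve, then $X_f$ is singular in codimension one.

**The range of $r$.** The condition $r<d$ cannot be relaxed. On a smooth projective $X$, every homologically trivial $d$-cycle lies in $A_d\subset\operatorname{Niv}_d$: take $W=X$ and let $\Gamma$ be the diagonal. This applies to the example above when $B$ is a point.

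**The degrees.** As noted in §1, Theorem B is sharp for $h=1$, $\lambda=0$ and $k=2n$. We do not claim that (3) is always optimal. For $(n,d,h,r)=(3,1,1,0)$ it reads $a\ge5$. The conclusion fails for $a\le3$ on the four-dimensional quadric, because homological and algebraic equivalence agree on Fano threefolds [BS].
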